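\documentclass[10pt]{article}

\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumerate}

\def\lra{\longrightarrow}
\def\x{\times}
\def\del{\partial}
\def\eps{\varepsilon}
\renewcommand{\phi}{\varphi}
\def\bbr{{\mathbb R}}
\def\bbz{{\mathbb Z}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\iNt}{int}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dEf}[thm]{Definition}
\newtheorem{question}{Question}

\title{Round handles and the existence of geodesible flows
in even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The subject of this paper is a question of Gluck \cite{Gl:1,Gl:2}.

\begin{question}
\label{quest:exist}
Which closed manifolds can be filled by geodesics? That is, when does a
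closed connected manifold $M$ carry a smooth Riemannian metric and a
smooth nowhere vanishing vector field all of whose orbits are
geodesics?
\end{question}

By the Poincar\'e--Hopf theorem, the Euler characteristic of $M$ has to
vanish. We will show that in even dimensions $n\geq 8$ there is no
other obstruction.

The metric can be eliminated from the problem. By work of Wadsley
\cite{Wd}, Gluck \cite{Gl:2} and Sullivan \cite{Su}, the vector fields
in question are exactly those of the following definition. Here and
below, everything is of class $C^\infty$.
\begin{dEf}
\label{def:geod}
A vector field $X$ on $M$ is {\em geodesible} if there is a 1-form
$\alpha$ on $M$ such that
\begin{enumerate}[(G1)]
\item $\alpha(X)>0$ everywhere, and
\item $\iota_X d\alpha=0$.
\end{enumerate}
We call a manifold geodesible if it carries such a vector field.
\end{dEf}
Given $\alpha$, the orbits of $X$ are geodesics of any metric for which
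$X/\alpha(X)$ is a unit normal of $\ker\alpha$. Suspensions, Reeb flows
and locally free circle actions are the basic examples.

For a given vector field, Sullivan \cite{Su} used the Hahn--Banach
theorem to show that geodesibility fails precisely when the cycle of
some invariant measure is a limit of boundaries of 2-chains tangent to
the flow. This is a serious restriction. For instance, Asimov
\cite{As:1} constructed nonsingular Morse--Smale flows on all closed
manifolds with $\chi=0$ of dimension at least four, but such a flow is
geodesible only if it is a suspension \cite{AG}.

In odd dimensions, Question~\ref{quest:exist} has been answered with
the help of open book decompositions. A geodesible flow on the binding
of an open book extends to the whole manifold, and by induction every
closed oriented manifold of odd dimension is geodesible. This was
announced by Gluck and proved by Hajduk and Walczak \cite{HW}. Cardona
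\cite{Ca} showed that the vector field can be chosen volume preserving
and in any homotopy class. In even dimensions the same argument applies
to open books whose binding is already known to be geodesible, as
remarked in \cite{Ca}. However, open books need not exist in even
dimensions: the signature is an obstruction \cite{Wi}, and there are
further ones coming from the fundamental group \cite{Qu}. Our main
result shows that none of them obstructs geodesible flows.
\begin{thm}
\label{thm:exist}
A closed connected manifold $M$ of even dimension $n\geq 8$ is
geodesible if and only if $\chi(M)=0$.
\end{thm}
No assumption is made on the fundamental group or on orientability.
Together with \cite{HW} and the obvious case of surfaces, the theorem
gives
\begin{cor}
\label{cor:all}
A closed connected oriented manifold of dimension $n\neq 4,6$ can be
filled by geodesics if and only if its Euler characteristic vanishes.
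\end{cor}
For example, the connected sum of two copies of ${\mathbb H}P^2$ and
two copies of $S^3\x S^5$ is geodesible. It has signature $2$, so it is
neither an open book nor a mapping torus. Once existence is known, one
is led to

\begin{question}
\label{quest:homotopy}
Which homotopy classes of nowhere vanishing vector fields contain a
geodesible one?
\end{question}

Our answer is the same as Cardona's in odd dimensions, although our
flows are not volume preserving.
\begin{thm}
\label{thm:homotopy}
On a closed connected manifold of even dimension $n\geq 8$, every
nowhere vanishing vector field is homotopic through such fields to a
geodesible one.
\end{thm}

The proof starts from an open book with singularities. In
\S~\ref{books} we construct a supply of geodesible manifolds to serve
as bindings. In \S~\ref{round} we find such a binding $B\subset M$ and
a circle valued function $\theta$ on its complement whose critical
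points form finitely many circles, arranged in linked pairs. The
reduction to handles of middle index in that section follows
Winkelnkemper \cite{Wi} and Quinn \cite{Qu}, and the passage to circles
uses Asimov's round handles \cite{As:1}.

The closed form $d\theta$ is positive on a gradient-like vector field
$Y$ except on the critical circles. To repair it, we need a 1-form
$\lambda$ with $\iota_Yd\lambda=0$ and nonzero periods on these
circles. The support of $d\lambda$ is then carried along by the flow
for all times, and in general we cannot make it close up. Instead we
let it accumulate on invariant sets along which $\lambda$ vanishes to
infinite order. This is the main new step, and it is carried out in
\S~\ref{contract}. It rests on a 1-form which an isotopy multiplies by
a constant $\kappa<1$. The form comes from an eigenform of a hyperbolic
toral automorphism, as in Carri\`ere's example \cite{Cr}, and is placed
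in $\bbr^3$ by means of the figure eight knot. The theorems are proved
in \S~\ref{flows}.

The construction of \S~\ref{contract} requires $n/2-1\geq 3$, and we do
not settle Question~\ref{quest:exist} in dimensions $4$ and $6$.

\section{Open books and geodesible boundaries}
\label{books}

An {\em open book} with binding $B$ is a decomposition
$N=(B\x D^2)\cup N'$ of a closed manifold together with a fibration
$\theta:N'\lra S^1=\bbr/\bbz$ which is the angular coordinate of $D^2$
near $\del N'=B\x S^1$. We begin with the extension lemma of \cite{HW},
in the form in which we need it.
\begin{lem}
\label{lem:extend}
Let $N=(B\x D^2)\cup N'$ with $B$ geodesible. Let $(X,\alpha)$ satisfy
(G1) and (G2) on $N'$ and agree with $(\del_\theta,d\theta)$ near
$\del N'$. Then $(X,\alpha)$ extends to such a pair on $N$. In
particular, an open book with geodesible binding is geodesible.
\end{lem}
\begin{proof}
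Let $(X_B,\alpha_B)$ satisfy (G1) and (G2) on $B$. Choose monotone
functions $a,b,c$ of the radius $r$ such that $b$ rises from $0$ to $1$
on $[\frac15,\frac25]$, $c$ rises from $0$ to $1$ on
$[\frac25,\frac35]$, and $a$ falls from $1$ to $0$ on
$[\frac35,\frac45]$, each being locally constant elsewhere. Set
$$
\alpha=a\,\alpha_B+b\,d\theta,\qquad X=(1-c)X_B+c\,\del_\theta .
$$
Then $\alpha(X)>0$ and $\iota_Xd\alpha=-((1-c)a'+cb')\,dr=0$. For an
open book, apply this to $d\theta$ and a lift of $\del_\theta$.
\end{proof}

We will use two known facts about handles, whose proofs are recalled in
the appendix. Corners are smoothed without mention. We also use
repeatedly that homotopic embeddings of a closed $p$-manifold into a
manifold of dimension at least $2p+2$ are isotopic.
\begin{lem}
\label{lem:split}
Let $H$ be a compact $(d+1)$-manifold built from handles of index at
most $k$, where $2k\leq d$. Then $H\cong Q\x[0,1]$, where $Q$ is built
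from handles of the same indices.
\end{lem}
A {\em round $j$-handle} is a copy of $S^1\x D^j\x D^k$ attached along
$S^1\x S^{j-1}\x D^k$. The next statement is Asimov's fundamental lemma
\cite{As:1}, with the attaching map made explicit.
\begin{lem}
\label{lem:asimov}
Let $V$ be a connected manifold of dimension $j+k$, where $j\geq 1$ and
$k\geq 3$, and let
$$
\phi:S^{j-1}\x\bbr^{k+1}\lra V,\qquad \phi':S^j\x\bbr^k\lra V
$$
be disjoint embeddings. Let $\gamma$ be a closed convex curve in a
2-plane of $\bbr^{k+1}$, framed by its normal in that plane and by
constant vectors. Let $A\cong S^1\x S^{j-1}$ be the framed connected
sum of $\phi(S^{j-1}\x\gamma)$ and $\phi'(S^j\x 0)$ along an arc
$\rho$.

Then, after isotopies of the attaching maps, the two handles attached
to $V\x[0,1]$ along $\phi$ and $\phi'$ together form the round
$j$-handle attached along $A$. The isotopies take place near the images
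of $\phi$, $\phi'$, the arc $\rho$ and the first handle.
\end{lem}

\begin{lem}
\label{lem:braid}
Let $N=(B\x D^2)\cup N'$ be an open book of dimension $2l\geq 4$, and
let $A\subset N$ be a framed disjoint union of copies of
$S^1\x S^{l-2}$. Suppose that the inclusion of $A$ is homotopic to a
map $g:A\lra N'$ for which $\theta\circ g$ is homotopic to the
projection onto $S^1$. Then the new boundary obtained by attaching
round $(l-1)$-handles along $A$ is an open book with binding $B$.
\end{lem}
\begin{proof}
By the homotopy lifting property we may assume that $\theta\circ g$ is
the projection. Since $2(l-2)+1<2l-1$, a perturbation along the fibres
of $\theta$ makes $g$ an embedding into $\iNt N'$. It is isotopic to
the inclusion, because $2\dim A+2=2l$. By the uniqueness of tubular
neighborhoods, we can then assume that the whole attaching map
$S^1\x S^{l-2}\x D^{l+1}\lra N'$ of each handle commutes with the
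projections to $S^1$. Its image is replaced by $S^1\x D^{l-1}\x S^l$,
and $\theta$ extends by the first coordinate.
\end{proof}

We write $E_j$ for the product of $S^j$ with a disk, the total
dimension being determined by the context, and $\natural$ for the
boundary connected sum. Thus $P\natural E_j$ is $P$ with a trivially
attached $j$-handle.
\begin{prop}
\label{prop:binding}
Let $P$ be a compact connected manifold of dimension $2l+1\geq 5$ built
from handles of index at most $l$. Then there are $a,b\geq 0$ such that
the boundary of $P\,\natural\, aE_{l-1}\,\natural\, bE_l$ is
geodesible.
\end{prop}
\begin{proof}
We argue by induction on $l$. Let $l=2$. The manifold $P\natural E_1$
is obtained from $S^1\x D^4$ by attaching handles of index $1$ and $2$.
We attach them one at a time, accompanying each 1-handle by a trivial
2-handle and each 2-handle by a trivial 1-handle. By
Lemma~\ref{lem:asimov}, each step is the attachment of a round
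1-handle. At the outset, the boundary of $S^1\x D^4=(S^1\x D^2)\x D^2$
is an open book with binding $T^2$. In a connected open book with
nonempty binding, every loop can be pushed off the binding and given
degree one under $\theta$ by adding meridians. So Lemma~\ref{lem:braid}
applies at each step. The final boundary is an open book with binding
$T^2$, and it is geodesible by Lemma~\ref{lem:extend}.

Now let $l\geq 3$. By two applications of Lemma~\ref{lem:split}, the
handles of $P$ of index less than $l$ form a product $Q\x D^2$, where
$Q$ has dimension $2l-1$ and handles of index at most $l-1$. By
induction, some $Q'=Q\,\natural\, a'E_{l-2}\,\natural\, b'E_{l-1}$ has
geodesible boundary. We recover $P$ from $Q'\x D^2$ by attaching
$a'$ handles of index $l-1$ and $b'$ handles of index $l$ which cancel
the new summands, as well as the $l$-handles of $P$. All of these are
attached disjointly to the open book
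$$
N=\del(Q'\x D^2)=(\del Q'\x D^2)\cup(Q'\x S^1).
$$
Add trivial handles of index $l-1$ or $l$ until both indices occur
equally often, and combine the handles in pairs by
Lemma~\ref{lem:asimov}. This presents some
$P\,\natural\, aE_{l-1}\,\natural\, bE_l$ as $Q'\x D^2$ with round
$(l-1)$-handles attached along a submanifold $A\subset N$.

Define $g:A\lra Q'\x S^1$ by taking the projection of
$A\subset Q'\x D^2$ to $Q'$ as first component, and the projection of
$S^1\x S^{l-2}$ to $S^1$ as second. Then $g$ and the inclusion are
homotopic in $Q'\x D^2$. They are also homotopic in $N$, because
$Q'\x D^2$ is built on $N$ with handles of index at least $l+2$.
Lemmas~\ref{lem:braid} and \ref{lem:extend} complete the induction.
\end{proof}

\section{Linked pairs of round handles}
\label{round}

From now on $M$ is closed and connected, with $\dim M=2m\geq 8$ and
$\chi(M)=0$.

By a {\em Seifert hypersurface} we mean a compact connected two-sided
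hypersurface $P\subset M$ with nonempty boundary $B$. Thicken it to
$P\x[0,1]$, and let $W=W(P)$ be the closure of the complement. We
regard $W$ as a cobordism from $P_-=P\x 1$ to $P_+=P\x 0$ which is a
product near $B\x[0,1]$. Handle decompositions of $W$ are built on
$P_-$ and respect this product structure. If $M'$ denotes the result of
joining $P_+$ to $P_-$ by a product cobordism, then
\begin{equation}
\label{eq:decomp}
M\cong (B\x D^2)\cup M'.
\end{equation}

In $E=S^j\x D^q$ we have the {\em core} $S^j\x 0$ with its product
framing, and a {\em meridian} $\{\sigma_0\}\x\{|x|=r\}$, which we frame
by the radial vector and a basis of $T_{\sigma_0}S^j$.
\begin{lem}
\label{lem:hopf}
Let $E=S^j\x D^q$, $q\geq 2$, be embedded in $S^{j+q+1}$ in the
standard way. Then $W(E)$ is obtained by attaching a $(j+1)$-handle
along the core and a $q$-handle along a meridian. In particular,
surgery on these two spheres turns $E$ into a manifold diffeomorphic to
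$E$ relative to the boundary.
\end{lem}
\begin{proof}
We have $W(E)=D^{j+1}\x S^q$, and $E_\pm=S^j\x D^q_\pm$ up to collars,
where $D^q_\pm$ are the hemispheres. The half $D^{j+1}\x D^q_-$ is a
$(j+1)$-handle attached along the core. The other half is a $q$-handle
attached along the belt sphere $0\x S^{q-1}$ of the first, with the
product framing. Moving $0$ to a point $\sigma_0\in\del D^{j+1}$ turns
this framed sphere into a meridian.
\end{proof}
Take the connected sum of $(M,P)$ and $(S^{2m},E_j)$ at boundary points
of the two hypersurfaces. This makes $P\natural E_j$ a Seifert
hypersurface in $M$, which we call the {\em stabilization of $P$ by
$E_j$}. By Lemma~\ref{lem:hopf}, it adds to a handle decomposition of
$W$ two handles of indices $j+1$ and $2m-1-j$. They are attached along
the core and a meridian of the new summand, away from all other
handles.

\begin{prop}
\label{prop:seifert}
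There are a Seifert hypersurface $P\subset M$ and an integer $a\geq 1$
with the following properties.
\begin{enumerate}[(i)]
\item $\del P$ is geodesible, $\pi_1(P)\lra\pi_1(M)$ is onto, and $P$
is the product of a compact manifold $Q$ with an interval.
\item $W(P)$ is obtained by attaching handles along disjoint framed
spheres $s_i,s_i',c_i,\mu_i\subset P$, $1\leq i\leq a$. Here
$\dim s_i=\dim s_i'=m-1$, $\dim c_i=m$, and $\mu_i$ is a meridian of
$c_i$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose a handle decomposition of $M$. By Lemma~\ref{lem:split}, the
handles of index at most $m-1$ form a product $P_0\x[0,1]$. The
inclusion $P_0\subset M$ is $(m-1)$-connected. The inclusion
$W(P_0)\subset M$ is $m$-connected, since $M$ is obtained from $W(P_0)$
by attaching handles of index at least $m+1$. Hence $W(P_0)$ is
$(m-1)$-connected relative to either end.

Recall that if a cobordism of dimension $n$ is $r$-connected relative
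to its lower end, $r\leq n-4$, and has no handles of index below $r$,
then its $r$-handles can be traded for $(r+2)$-handles \cite{Wa}.
Applying this from below for $r\leq m-2$ and from above for
$r\leq m-1$, we are left with handles of indices $m-1$ and $m$. The
boundary map $C_m\lra C_{m-1}$ of the handle complex over
$\bbz[\pi_1M]$ is onto, again by $(m-1)$-connectivity.

A stabilization by $E_{m-1}$ adds two $m$-handles with boundary zero in
this complex. Stabilize until there are more of these than there are
$(m-1)$-handles. For each $(m-1)$-handle, slide one of the new handles
over the old $m$-handles until its boundary is the corresponding basis
element of $C_{m-1}$. By the Whitney trick the two then cancel
\cite{Ke}. We obtain a Seifert hypersurface $P_1$, built from handles
of index at most $m-1$, such that $W(P_1)$ has $k\geq 1$ handles of
index $m$ and no others.

Apply Proposition~\ref{prop:binding} to $P_1$, with $l=m-1$, to get
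numbers $a$ and $b$. Let
$$
P=P_1\,\natural\, aE_m\,\natural\, bE_{m-1}
$$
be the corresponding stabilization. In dimension $2m-1$ both $E_m$ and
$E_{m-2}$ have boundary $S^m\x S^{m-2}$, so $\del P$ is geodesible. By
Lemma~\ref{lem:split}, $P_1$ is a product with an interval, and hence
so is $P$. This proves (i). The cobordism $W(P)$ has $k+2b$ handles of
index $m$, and $a$ handles of each of the indices $m\pm1$, attached
along the cores $c_i$ and meridians $\mu_i$ of the summands $E_m$. From
(\ref{eq:decomp}) we get
$$
0=\chi(M)=\chi(\del P)+(-1)^m(k+2b-2a).
$$
As $\del P$ is geodesible, $\chi(\del P)=0$. So there are exactly
$2a>0$ handles of index $m$, which proves (ii).
\end{proof}

We fix $P$ and $W=W(P)$ as in the proposition and pass to round
handles. Let $J=[-1,1]$, and let $D_r\subset\bbr^{m-1}$ be the closed
disk of radius $r$.
\begin{prop}
\label{prop:round}
There are a function $f:W\lra[0,\frac12]$ with $f^{-1}(0)=P_-$ and
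$f^{-1}(\frac12)=P_+$, and a vector field $Y$ on $W$, both standard on
the product near $B\x[0,1]$, with the following properties.
\begin{enumerate}[(W1)]
\item We have $df(Y)>0$ outside $2a$ circles in the interior of $W$.
Each circle has a neighborhood $S^1\x D^j\x D^k$ with coordinates
$(\psi,y_1,y_2)$ in which $Y=(0,-y_1,y_2)$ and
$f=\frac14-|y_1|^2+|y_2|^2$.
\item There is a compact set $K\subset\iNt P$ such that the orbit
starting at any point $p\in P_-\setminus K$ ends at the same point $p$
of $P_+$.
\item There are disjoint compact unions of orbits $N_i\cong J\x W_0$,
$1\leq i\leq a$, on which $Y$ is tangent to the second factor. Each of
the circles meets $\bigcup N_i$ in a single arc $J\x\{\mathrm{pt}\}$.
\item The sets $N_i\cap P_\pm$ are the images of embeddings
$$
e_i^\pm:J\x S^{m-1}\x D_4\lra K
$$
which preserve the coordinate in $J$. For $|x|\geq 3$, the orbit
starting at $e_i^-(\psi,\sigma,x)$ ends at $e_i^+(\psi,\sigma,x)$.
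\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{lem:asimov}, the handles on $s_i$ and $c_i$ form a round
$m$-handle, attached along some $A_i\cong S^1\x S^{m-1}$. We form the
connected sum away from the point of $c_i$ encircled by $\mu_i$, so
that $\mu_i$ becomes a meridian of $A_i$. Choose a tubular neighborhood
of $A_i$ with coordinates
$$
(\psi,\sigma,x)\in S^1\x S^{m-1}\x\bbr^{m-1},\qquad
\psi\in\bbr/2\pi\bbz,
$$
which meets none of the other attaching regions except that of $\mu_i$.
We can assume that the round handle is attached along $\{|x|\leq 1\}$
and that $\mu_i=\{\psi=0,\ \sigma=\sigma_0,\ |x|=2\}$.

The functions $\psi$, $\sigma$ and $|x|$ are normal coordinates for
$\mu_i$ compatible with its framing. In the $(\psi,|x|)$-plane, choose
a closed convex curve $\gamma$ in the region $|\psi|<2$, $|x|\geq 2$,
which meets the strip $|\psi|\leq 1$ in the two segments $|x|=2$ and
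$|x|=5$. Apply Lemma~\ref{lem:asimov} to $\mu_i$ and $s_i'$, using
$\gamma$ and an arc $\rho_i$ which avoids the other attaching regions
and all of the sets
$$
T_i=\{|\psi|\leq 1,\ |x|\leq 4\}=J\x S^{m-1}\x D_4 .
$$
We get a round $(m-1)$-handle attached along some $A_i'$, and all the
$A_i$ and $A_i'$ are disjoint. We have
$$
A_i\cap T_i=J\x S^{m-1}\x 0,\qquad
A_i'\cap T_i=J\x\{\sigma_0\}\x\{|x|=2\},
$$
and we parametrize $\gamma$ by $\psi$ along the inner segment. Thus
inside $T_i$ the framed attaching regions are the products of $J$ with
the core and a meridian of $S^{m-1}\x D_4$. We take them so thin that
they lie in $\{|x|<3\}$ there.

Now realize $W$ as the trace of these surgeries with its standard
function and gradient-like field, as in \cite[Theorem 3.12]{Mi} with an
additional factor $S^1$. Then (W1) holds, and (W2) holds if $K$ is the
complement of a thin collar of $\del P$. The part $N_i$ of $W$ over
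$T_i$ is $J\x W_0$, where $W_0$ is the trace of the surgeries on the
core and the meridian of $S^{m-1}\x D_4$. This gives (W3). By
Lemma~\ref{lem:hopf}, applied to $S^{m-1}\x D_3$, the upper end of
$W_0$ can be identified with $S^{m-1}\x D_4$ so that the flow induces
the identity on $\{|x|\geq 3\}$. This gives (W4).
\end{proof}

\section{One-forms contracted by an isotopy}
\label{contract}

The embeddings $e_i^+$ and $e_i^-$ need not be isotopic in $P$. In this
section we show that, for a suitable 1-form on their common domain,
this does not matter. All isotopies are compactly supported and start
at the identity.

\begin{lem}
\label{lem:model}
For $m\geq 4$ there are a compactly supported 1-form $\beta$ on
$\bbr^m=\bbr^{m-1}\x\bbr$, an isotopy $F_t$ of $\bbr^{m-1}$ and a
number $0<\kappa<1$ such that
\begin{enumerate}[(i)]
\item $(F_1\x\id)_*\beta=\kappa\beta$, and
\item some diffeomorphism from $\bbr^m$ to the interior of $J\x D_4$
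takes $\beta$ to a form which is closed near $J\x D_3$ and has nonzero
integral over $J\x 0$.
\end{enumerate}
\end{lem}
\begin{proof}
The figure eight knot is the binding of an open book on $S^3$ whose
page is a torus with one hole, and whose monodromy acts on homology by
a matrix $\Lambda\in SL_2(\bbz)$ of trace $3$. Let $\kappa<1$ be its
smaller eigenvalue, and let $u\neq 0$ be a linear function on $\bbr^2$
with $u\circ\Lambda=\kappa^{-1}u$.

We first make the form $du$ on $T^2$ vanish on a hole. Let
$(r,\vartheta)$ be polar coordinates at $0\in T^2$, and write
$r=e^{-1/s}$. Let $\Sigma$ be the surface obtained from
$T^2\setminus 0$ by adding the annulus $-1\leq s\leq 0$ in the
coordinates $(s,\vartheta)$. Near the origin $u$ is the product of
$e^{-1/s}$ with a smooth function of $\vartheta$. So $du$ extends by
zero to a smooth closed form $\eta$ on $\Sigma$. In polar coordinates
$\Lambda$ has the form
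$(r,\vartheta)\mapsto(c(\vartheta)r,g(\vartheta))$, which becomes
$$
(s,\vartheta)\longmapsto
\Big(\frac{s}{1-s\log c(\vartheta)},\ g(\vartheta)\Big).
$$
This is a diffeomorphism near $s=0$, and $g$ preserves the orientation
of the circle. Hence $\Lambda$ extends to a diffeomorphism $h$ of
$\Sigma$ which is the identity near $\del\Sigma$, and
$h_*\eta=\kappa\eta$. A mapping class of the torus with one hole is
determined by its action on homology up to Dehn twists about the
boundary. After composing $h$ with such twists in the added annulus, we
may therefore assume that $h$ is the monodromy of the figure eight
knot.

Thus the mapping torus $\Sigma\x\bbr/(z,t+1)\sim(h(z),t)$ embeds in
$\bbr^3$. Extend $\del_t$ to a compactly supported vector field on
$\bbr^3$, and let $F'_t$ be its flow. Let $p$ be a function supported
in $(-\frac12,\frac12)$ with $p=1$ near $0$. The form $\beta'=p(t)\eta$
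extends by zero to $\bbr^3$. Since $F'_1(z,t)=(h(z),t)$, we have
$(F'_1)_*\beta'=\kappa\beta'$. On
$\bbr^m=\bbr^3\x\bbr^{m-4}\x\bbr$, with coordinates $(y,v,w)$, set
$$
\beta=b(v,w)\,\beta',\qquad F_t(y,v)=(F'_{t\,b_1(v)}(y),v).
$$
Here $b$ and $b_1$ have compact support, $b=1$ near $0$, and $b_1=1$ on
the projection of $\supp b$. Then (i) holds.

The closed geodesic of $T^2$ through $0$ in the direction $(1,0)$ gives
an arc in $\Sigma$ with ends on $\del\Sigma$. The integral of $\eta$
over it is $u(1,0)$, which is nonzero because $\kappa$ is irrational.
Place this arc at $t=0$, $v=0$, $w=0$. Then $\beta$ is closed near the
arc, and it vanishes near the lines through its ends in the
$w$-direction. So we can continue the arc outside $\supp\beta$ to an
embedded line which agrees with a coordinate axis outside a compact
set. As $m\geq 4$, an isotopy moves this line to the axis. Rescaling
along the axis and radially away from it gives (ii).
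\end{proof}

\begin{dEf}
A {\em model form} on a $(2m-1)$-manifold is a 1-form
$e_*(\pr^*\beta)$, extended by zero, where $L$ is a closed
$(m-1)$-manifold, $e$ is an embedding of $L\x\bbr^m$ into the interior
of the manifold, and $\pr$ is the projection to $\bbr^m$.
\end{dEf}

\begin{lem}
\label{lem:flat}
Let $Q$ be a $(2m-2)$-manifold without boundary. Every model form on
$Q\x\bbr$ is carried by an isotopy to a form $\bar\beta$ such that
$$
(G_1\x\id)_*\bar\beta=\kappa\bar\beta
$$
for some isotopy $G_t$ of $Q$.
\end{lem}
\begin{proof}
After rescaling, $F_t$ is supported in the interior of the unit disk
$D\subset\bbr^{m-1}$, and $\beta$ in the interior of $D\x[-1,1]$. We
write $(z,w)$ for the coordinates on $\bbr^{m-1}\x\bbr$.

The compression theorem of Rourke and Sanderson \cite{RS} says that a
closed submanifold of $Q\x\bbr$ of dimension less than $\dim Q$,
equipped with a normal vector field, can be isotoped together with this
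field so that the field points in the direction of $\bbr$. Apply it to
$e(L\x 0)$ and the field $e_*\del_w$. The projection to $Q$ is then an
immersion of $L$, framed by the remaining $m-1$ normal vectors. As
$\dim Q=2\dim L$, after a perturbation its only multiple points are
finitely many transverse double points.

Near each double point choose coordinates
$(z,z')\in\bbr^{m-1}\x\bbr^{m-1}$ in which the two sheets are the
coordinate planes, and such that at the origin their framings are the
coordinate frames. Deform the framings to be constant nearby, and the
height function $H:L\lra\bbr$ to be constant near each preimage of a
double point. Use the normal exponential map of a metric which is
Euclidean in these charts, and rescale. We obtain an immersion
$j:L\x D\lra Q$, compatible with the framing, whose only
identifications are
\begin{equation}
\label{eq:plumb}
j(\sigma_1(z'),z)=j(\sigma_2(z),z'),\qquad z,z'\in D.
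\end{equation}
Here there is one pair of embeddings $\sigma_1,\sigma_2:D\lra L$ for
each double point. These disks are disjoint, and $H$ takes two
different constant values on the disks of each pair. So for small
$\delta>0$,
$$
\bar e(\sigma,z,w)=(j(\sigma,z),\,H(\sigma)+\delta w)
$$
is an embedding of $L\x D\x[-1,1]$. By the uniqueness of tubular
neighborhoods it is isotopic to the restriction of $e$. We put
$\bar\beta=\bar e_*(\pr^*\beta)$.

Let $F^L_t$ be the isotopy of $L$ which is given by $F_t$ on each of
the parametrized disks and is the identity elsewhere. Define
$$
G_t(j(\sigma,z))=j(F^L_t(\sigma),F_t(z)).
$$
This respects (\ref{eq:plumb}): in the chart at a double point, both
sheets prescribe the map $F_t\x F_t$. Moreover $G_t$ is the identity
near the frontier of the image of $j$, so it extends to an isotopy of
$Q$. Since $H\circ F^L_1=H$, we have
$$
(G_1\x\id)\circ\bar e=\bar e\circ(F_1^L\x F_1\x\id).
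$$
The form $\pr^*\beta$ is not affected by diffeomorphisms of $L$, so the
claim follows from Lemma~\ref{lem:model}(i).
\end{proof}

The point of Lemma~\ref{lem:flat} is that $G_t$ does not depend on the
last coordinate. It can therefore act on infinitely many translates of
$\bar\beta$ at once, however thin we make them.
\begin{prop}
\label{prop:absorb}
Let $P=Q\x[-2,2]$, where $Q$ is compact of dimension $2m-2$. Let
$\beta_+$ and $\beta_-$ be model forms on $P$, and let $K\subset\iNt P$
be compact. Then there are a smooth 1-form $\zeta$ with compact support
in $\iNt P\setminus K$ and an isotopy $\Phi_t$ of $\iNt P$ such that
\begin{equation}
\label{eq:absorb}
(\Phi_1)_*(\beta_++\zeta)=\beta_-+\zeta .
\end{equation}
\end{prop}
\begin{proof}
Denote the coordinate on $[-2,2]$ by $s$, and set $\tau=\tan(\pi s/2)$
for $|s|<1$. After reparametrizing the interval, we may assume that $K$
and the tubes carrying $\beta_\pm$ (cut down to relatively compact
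ones) lie in
$$
U=\iNt Q\x\{0<\tau<1\}.
$$
Apply Lemma~\ref{lem:flat} in $U$. We get diffeomorphisms $\Psi_\pm$,
isotopic to the identity with support in $U$, and isotopies $G_t^\pm$
of $\iNt Q$, such that $\bar\beta_\pm=(\Psi_\pm)_*\beta_\pm$ is
multiplied by $\kappa$ under $(G_1^\pm\x\id)_*$.

The vector field $\del_\tau=\frac2\pi\cos^2(\pi s/2)\,\del_s$ extends
smoothly across $s=\pm1$. Cut it off near $s=\pm2$ and near $\del Q$,
and let $T$ be its time one map. We arrange that $T$ is the shift
$\tau\mapsto\tau+1$ over a neighborhood of the projections of
$\supp\bar\beta_\pm$ to $Q$. Define
\begin{equation}
\label{eq:zeta}
\zeta=\sum_{i=1}^\infty\kappa^{i-1}\,T^i_*\bar\beta_+
+\sum_{i=1}^\infty\kappa^{i-1}\,T^{-i}_*\bar\beta_- .
\end{equation}
The terms are supported in the disjoint slabs $i<\tau<i+1$ and
$-i<\tau<-i+1$. We have $\del_s=\frac\pi2(1+\tau^2)\del_\tau$ and
$d\tau=\frac\pi2(1+\tau^2)\,ds$. So for every $k$ the $C^k$-norm of
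$T^{\pm i}_*\bar\beta_\pm$ on $P$ grows at most polynomially in $i$.
Hence (\ref{eq:zeta}) converges in $C^\infty$, and $\zeta$ has compact
support in $\iNt P\setminus U$.

Use the isotopies $G_t^\pm$, with $t$ a function of $s$, to define a
diffeomorphism $G$ of $P$ which preserves $s$ and equals
$$
\begin{array}{ll}
G_1^+\x\id & \text{on } \{\tau\geq 1\},\\[2pt]
\id & \text{on } \{|\tau|\leq 1-\delta\}\text{ and near } \del P,\\[2pt]
(G_1^-)^{-1}\x\id & \text{on } \{\tau\leq -1\}.
\end{array}
$$
We take $\delta>0$ so small that $G$ fixes $\bar\beta_+$ and
$T^{-1}_*\bar\beta_-$. Then
$$
G_*(\bar\beta_++\zeta)=\sum_{i=0}^\infty\kappa^{i}\,T^i_*\bar\beta_+
+T^{-1}_*\bar\beta_-
+\sum_{i=2}^\infty\kappa^{i-2}\,T^{-i}_*\bar\beta_- ,
$$
and $T_*$ takes the right hand side to $\bar\beta_-+\zeta$. The maps
$\Psi_\pm$ fix $\zeta$. Therefore
$\Phi_1=\Psi_-^{-1}\circ T\circ G\circ\Psi_+$ satisfies
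(\ref{eq:absorb}). Each of its four factors is the end of an isotopy of
$\iNt P$.
\end{proof}

\section{Geodesible flows in even dimensions}
\label{flows}

We now assemble the pieces. Let $P$, $W$, $f$ and $Y$ be as in
\S~\ref{round}, with $Y$ normalized so that $df(Y)=1$ near $\del W$. A
1-form on a level set has a unique extension along the orbits of $Y$
which is invariant and vanishes on $Y$. We call this its {\em invariant
extension}; its differential is annihilated by $\iota_Y$.

\subsubsection*{Proof of Theorem~\ref{thm:exist}}

Only the sufficiency of $\chi(M)=0$ needs proof. We first construct a
1-form on $W$ with nonzero periods on the critical circles.

Regard $\beta$ as a form on $J\x D_4$ by Lemma~\ref{lem:model}(ii).
Near $J\x D_3$ we have $\beta=dS$, where $S=0$ near $\psi=-1$ and $S$
is a constant $S_0\neq 0$ near $\psi=1$. Pull $\beta$ back to
$J\x S^{m-1}\x D_4$ and push it forward by all the $e_i^\pm$. This
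defines model forms $\beta_\pm$ on $P_\pm$, with $L$ a union of $a$
spheres.

We define a form $\lambda_0$ on each $N_i$. On the orbits with
$|x|\geq 3$ it is the invariant extension of $\beta_-$, which by (W4)
is also that of $\beta_+$. Let $N_i'$ be the closure of the rest of
$N_i$. Choose a smooth function $\tilde S$ on $N_i'$ which equals $0$
near $\psi=-1$ and $S_0$ near $\psi=1$, and which near $P_\pm$ and near
the orbits with $|x|=3$ is obtained by extending $S$ constantly along
orbits. These prescriptions are compatible by (W3) and (W4). Put
$\lambda_0=d\tilde S$ on $N_i'$, and extend $\lambda_0$ by zero to $W$.

Then $\iota_Yd\lambda_0=0$, and near $P_\pm$ the form $\lambda_0$ is
the invariant extension of $\beta_\pm$. By (W3), $\lambda_0$ is closed
near each critical circle, with period $\pm S_0$. Choose the direction
of the coordinate $\psi$ in (W1) so that this period is positive. After
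adding the differential of a function supported near the circles, we
have
$$
\lambda_0=c\,d\psi,\qquad c=|S_0|/2\pi,
$$
on an open neighborhood $O$ of the circles contained in the charts of
(W1).

Next we close up. Let $\zeta$ and $\Phi_t$ be given by
Proposition~\ref{prop:absorb} for $\beta_\pm$ and the set $K$ of (W2).
Write the manifold $M'$ of (\ref{eq:decomp}) as
$$
M'=W\cup\big(P\x[\tfrac12,1]\big),
$$
and let $\theta:M'\lra\bbr/\bbz$ be equal to $f$ on $W$ and to the
second coordinate on the product. Extend $Y$ over the product, with
$d\theta(Y)=1$, so that its flow from $P_+=P\x\frac12$ to $P_-=P\x 1$
is $\Phi_1$, and so that $Y=\del_\theta$ near $\del M'$.

On $W$, let $\lambda$ be the sum of $\lambda_0$ and the invariant
extension of $\zeta$. By (W2) the latter is smooth, vanishes near the
critical circles and restricts to $\zeta$ at both ends. Shrinking $O$,
we still have $\lambda=c\,d\psi$ on $O$. On the product, let $\lambda$
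be the invariant extension of $\beta_++\zeta$. By (\ref{eq:absorb}) it
restricts to $\beta_-+\zeta$ on $P_-$. So the two definitions fit
together to a smooth 1-form on $M'$. It vanishes near $\del M'$ and
satisfies $\iota_Yd\lambda=0$.

Finally, choose a function $\nu\geq 0$ with compact support in $O$
which is independent of $\psi$ and positive on the circles, and set
\begin{equation}
\label{eq:final}
X=Y+\nu\,\del_\psi,\qquad \alpha=d\theta+\eps\lambda .
\end{equation}
Since $d\lambda=0$ on $O$, we have $\iota_Xd\alpha=0$ everywhere. On
$O$,
$$
\alpha(X)=2|y_1|^2+2|y_2|^2+\eps c\,\nu
$$
is positive for every $\eps>0$. On the compact set $M'\setminus O$ we
have $X=Y$ and $d\theta(Y)>0$, so $\alpha(X)>0$ there for small $\eps$.
As $B=\del P$ is geodesible, Lemma~\ref{lem:extend} extends
$(X,\alpha)$ to $M$. \hfill $\Box$

\subsubsection*{Proof of Theorem~\ref{thm:homotopy}}

We vary the choices made above, in the spirit of Asimov's argument for
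Morse--Smale fields \cite{As:2}. Recall how nowhere vanishing vector
fields $V,V'$ on a closed connected manifold of dimension at least four
are compared \cite{Ko}. The zero set of a generic homotopy between them
is a closed 1-manifold in $M\x[0,1]$. Its normal bundle is identified
with the pullback of $TM$, so it is stably framed and defines a class
$$
d(V,V')\in\Omega_1^{\mathrm{fr}}(M)=H_1(M;\bbz)\oplus\bbz/2 .
$$
This class is additive under concatenation, and it vanishes if and only
if $V$ and $V'$ are homotopic through nowhere vanishing fields. It is
therefore enough to show that every class occurs as $d(X,X')$, where
$X$ is one fixed field produced by our construction and $X'$ is
another. We keep the data of Proposition~\ref{prop:seifert} and the
extension over $B\x D^2$ fixed.

{\em The component in $H_1(M;\bbz)$.} The handle decomposition of
Proposition~\ref{prop:seifert} determines a gradient-like field $Y_0$
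on $W$ with one zero in each handle. Isotopies of attaching maps are
realized in $W$ by homotopies of this field which neither move nor
create zeros \cite[\S 4]{Mi}. After the isotopies of
Lemma~\ref{lem:asimov}, the field on each round handle can be taken to
be $Y+\nu\sin(\psi-\psi_0)\,\del_\psi$. Deforming $\sin(\psi-\psi_0)$
linearly to $1$ gives $X$ on $W$. The zero set of this last homotopy is
an arc over one half of each critical circle. On $P\x[\frac12,1]$ the
field $X$ is linearly homotopic to $\del_\theta$ without zeros.

We have thus joined a fixed vector field to $X$ by a homotopy whose
zero set consists of one arc for each round handle. The arc connects
the zeros of the two handles that were combined. In $M$ it is homotopic
relative to its ends to the path which descends from the first zero to
its attaching sphere, follows the arc $\rho$ of Lemma~\ref{lem:asimov},
and ascends to the second zero. Consequently, if we change the arc
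$\rho_1$ in the proof of Proposition~\ref{prop:round} by a loop in $P$
and keep the other arcs, then the first component of $d(X,X')$ is the
homology class of this loop, up to sign. The sets which $\rho_1$ has to
avoid are neighborhoods of subcomplexes of codimension at least three,
and $\pi_1(P)\lra\pi_1(M)$ is onto. So every element of $H_1(M;\bbz)$
occurs.

{\em The component in $\bbz/2$.} In the construction of $A_1'$, choose
$\gamma$ symmetric about the line $|x|=\frac72$, and let $\rho_1$ start
on this line. Rotate $\gamma$ by the angle $\pi$ about the line, using
one of the $\sigma$-directions, and drag the connecting tube along
outside $T_1$. This is an isotopy of $A_1'$ in the complement of the
other attaching regions which interchanges the two straight segments of
$\gamma$. The proof of Proposition~\ref{prop:round} applies equally to
the new position, but the critical circle $C$ of this round handle now
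crosses $N_1$ in the opposite direction.

So the period of $\lambda_0$ on $C$ changes sign, while the other
periods do not. The resulting geodesible field $X'$ is homotopic to the
field obtained from (\ref{eq:final}) by replacing $\nu\,\del_\psi$ with
$-\nu\,\del_\psi$ near $C$ alone. The linear homotopy from $X$ to this
field vanishes, transversally, on exactly one copy of $C$. Near $C$ it
is invariant under rotation in $\psi$, so $C$ receives the Lie framing,
which generates $\Omega_1^{\mathrm{fr}}(\mathrm{pt})=\bbz/2$. Moreover
$C$ is homotopic to a copy of $\gamma$ and hence contractible. Thus
$d(X,X')=(0,1)$. This modification is available for every choice of
$\rho_1$, so all classes occur. \hfill $\Box$

\section*{Appendix: Proofs of Lemmas~\ref{lem:split} and
\ref{lem:asimov}}

For Lemma~\ref{lem:split} we use induction on the number of handles,
0-handles being obvious. Suppose that a $j$-handle, $1\leq j\leq k$, is
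attached to $Q\x[0,1]$, where $Q$ has a spine of dimension at most $k$.
Since $(j-1)+k<d$, the attaching sphere can be pushed off the spines of
$Q\x 0$ and $Q\x 1$. It is then homotopic in $\del(Q\x[0,1])$ to a map
into $\del Q\x\frac12$. As $2j\leq d$, this map can be chosen to be an
embedding, and the homotopy to be an isotopy. The last vector of the
framing and the direction of $[0,1]$ are now two nowhere vanishing
sections of a bundle of rank $d-j+1$ over $S^{j-1}$. They are homotopic
because $j-1<d-j$. After deforming the framing accordingly, the handle
is the product of an interval with a $j$-handle attached to $Q$.
\hfill $\Box$

\medskip

For Lemma~\ref{lem:asimov}, start from the round handle attached along
$A$. Choose a short arc $I\subset\gamma$ away from $\rho$, and let $I'$
be the complementary arc. The round handle is the union of the
$j$-handle $h=I\x D^j\x D^k$ and the $(j+1)$-handle
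$h'=I'\x D^j\x D^k$. The first is attached along
$\phi(S^{j-1}\x R)$, where $R=I\x D^k$ is a small box in $\bbr^{k+1}$.
So it is isotopic to the handle given by $\phi$.

The attaching sphere of $h'$ is the framed connected sum of
$\phi'(S^j\x 0)$ with the sphere
$$
Z=\phi(S^{j-1}\x I')\cup(D^j\x\del I)
$$
in the new boundary. Let $\Delta$ be the planar disk bounded by
$\gamma$, with the interior of $R$ removed. Its boundary consists of
$I'$ and an arc $I''\subset\del R$. Then $Z$ bounds the $(j+1)$-disk
$$
\phi(S^{j-1}\x\Delta)\cup(D^j\x I''),
$$
and the framing of $Z$ consists of its normal in this disk and a
framing of the disk. The disk is disjoint from the image of $\phi'$.
Since $(j+1)+1<j+k$, we may assume that it also misses the interior of
$\rho$. Shrinking $Z$ across the disk and then retracting along $\rho$
is an isotopy of the attaching map of $h'$ to $\phi'$. \hfill $\Box$

\end{document}
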